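\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Rdb}{\mathbb{R}}
\newcommand{\Cdb}{\mathbb{C}}
\newcommand{\Zdb}{\mathbb{Z}}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Noncommutative function algebras in rigid factors]{Triangularization of noncommutative function algebras in rigid II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Arveson's noncommutative $H^\infty$ algebras (subdiagonal algebras) in a II$_1$ factor generated by a representation of a higher rank lattice, such as $\mathrm{SL}_3(\Zdb)$, or of a group with a sufficiently expanding link, such as a random hyperbolic group. We prove that every proper subdiagonal algebra of such a factor has a nontrivial invariant projection. Indeed it is a nest subalgebra, modified only on the continuous part of the diagonal of the nest. No relation between the algebra and the group is assumed, and the representing measure need not preserve the trace. The conclusion fails in the hyperfinite and free group factors, but every separable II$_1$ factor embeds in one in which it holds. The proofs combine Cotlar's identity for the noncommutative Hilbert transform with the rigidity of Schur multipliers and with Garland's spectral method.
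\end{abstract}

\maketitle

\section{Introduction}

A character of a function algebra, together with a representing measure $\mu$, gives a weak* closed subalgebra $H^\infty(\mu)$ of $L^\infty(\mu)$. Much of the function theory of the disk is available when this algebra and its complex conjugate span a weak* dense subspace. The noncommutative version of this situation is due to Arveson \cite{Arv}. A weak* closed unital subalgebra $\A$ of a von Neumann algebra $\M$ is {\em subdiagonal} if $\A+\A^*$ is weak* dense in $\M$, and there is a faithful normal conditional expectation $\Phi$ from $\M$ onto $\D=\A\cap\A^*$ which is multiplicative on $\A$. In the language of Blecher and Labuschagne \cite{BL}, $\Phi_{|\A}$ is a $\D$-character and $\Phi$ is a noncommutative representing measure for it. Their paper starts with an algebra and constructs representing measures. Here we start with $\M$, and ask which noncommutative function algebras it can carry.

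For $\M=B(H)$ the answer is known. Ji, Ohwada and Saito \cite{JOS} proved that every subdiagonal algebra of $B(H)$ is the algebra of operators which are block upper triangular for an atomic nest. In a II$_1$ factor there are examples of two quite different kinds. Every nest of projections again gives a subdiagonal algebra. On the other hand, if $\M=\D\rtimes\Lambda$ for a nontrivial left-ordered group $\Lambda$, then the elements with Fourier coefficients supported in the positive cone form a proper subdiagonal algebra. This one is {\em transitive}: $0$ and $1$ are the only projections $p\in\M$ with $p^\perp\A p=0$. Thus the hyperfinite factor and the free group factors have proper transitive subdiagonal algebras. Classification results in II$_1$ factors have assumed extra structure, for example that $\A$ contains a Cartan subalgebra \cite{MSS}. As far as we know, no II$_1$ factor was known to be free of proper transitive subdiagonal algebras.

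We prove that the picture in $B(H)$ returns when the factor is sufficiently rigid. Let $\Gamma$ be a group of one of the following two types:
\begin{itemize}
\item[(L)] a lattice in a connected semisimple Lie group with finite center, all of whose simple factors have real rank at least $2$;
\item[(S)] a group with a link of spectral norm less than $1/16$, in the sense of Section \ref{links}.
\end{itemize}
The first class contains $\mathrm{SL}_n(\Zdb)$ for $n\geq3$. The second contains random triangular groups at densities between $1/3$ and $1/2$, which are hyperbolic. Our main result, Theorem \ref{main}, says the following.
\begin{quote}
{\em Let $\M$ be a II$_1$ factor generated by a projective unitary representation of $\Gamma$, or an amplification of such a factor. Let $\A$ be any subdiagonal algebra of $\M$. Then $f\M f\subset\D$ for every atom $f$ of the nest of $\A$-invariant projections. In particular $\A$ is transitive only if $\A=\M$.}
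\end{quote}
It follows that the subdiagonal algebras of $\M$ correspond bijectively to pairs consisting of a nest and a subdiagonal algebra of the continuous part of its relative commutant (Theorem \ref{class}). Such pairs give subdiagonal algebras in every II$_1$ factor, so these factors have only the unavoidable examples.

Some hypothesis on $\A$ is needed for an invariant projection theorem of this kind. Haagerup and Schultz \cite{HS} found invariant projections for operators whose Brown measure is not a point mass. However, building on \cite{OAI}, Chan \cite{Chan} showed that every separable II$_1$ factor contains an operator with no nontrivial invariant projection.

Our theorem is also a von Neumann algebraic form of non-orderability. Witte Morris \cite{WM} proved that finite index subgroups of $\mathrm{SL}_n(\Zdb)$, $n\geq 3$, are not left-orderable. Deroin and Hurtado \cite{DH} proved this for irreducible higher rank lattices in general, and Orlef \cite{Or} for Gromov's random groups. Those results exclude the subdiagonal algebras of $L(\Gamma)$ which are spanned by a positive cone. A general subdiagonal algebra has no relation to $\Gamma$, and gives no action of $\Gamma$ on the line to study.

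We work instead with the Riesz projections of $\A$. We show that they can be averaged over $\Gamma$ to multiplication operators, {\em uniformly on the unit ball} of $\M$. The spectral projections of the resulting multipliers turn out to be $\A$-invariant. The uniformity allows us to pass to the limit in Cotlar's identity, which shows that the multipliers cannot all be scalars unless $\A=\M$. For the Hilbert transform of a subdiagonal algebra see \cite{MW,Ran,Ji}, and for other noncommutative uses of Cotlar's identity see \cite{MR,GPX}.

The paper is arranged as follows. Section \ref{prelim} collects facts about Riesz projections, and Section \ref{nests} gives a criterion for a projection to be invariant. In Section \ref{lattices} we prove the averaging theorem for groups of type (L), using the estimates for Schur multipliers of Lafforgue and de la Salle \cite{LdS} and de Laat \cite{dL}. In Section \ref{links} we prove it for groups of type (S), by a nonlinear variant of the method of Garland \cite{Gar} and \.Zuk \cite{Zuk}. These two sections are independent of each other. Section \ref{triang} contains the main theorem, and Section \ref{apps} the classification and some applications.

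As for notation, from now on $\M$ is a II$_1$ factor with separable predual and tracial state $\tau$. We write $L^p=L^p(\M,\tau)$ and $\langle x,y\rangle=\tau(xy^*)$. The symbols $\A,\D,\Phi$ are as above, and $\A_0=\A\cap\ker\Phi$. We do not assume that $\tau\circ\Phi=\tau$. Every subdiagonal algebra is maximal among those with the same $\Phi$. This is due to Exel \cite{Ex} when $\Phi$ preserves the trace, and to Ji \cite{Jimax} in general. The reader may equally well include maximality in the definition, since each of our constructions preserves it by fact (a) below.

\section{Preliminaries on subdiagonal algebras and Riesz projections}\label{prelim}

Write $\varphi=\tau\circ\Phi=\tau(k\,\cdot)$, where $k\in L^1$ is positive and nonsingular. Then $k$ commutes with $\D$. For $1\leq p<\infty$ let $L^p_+$ and $L^p_0$ be the closures in $L^p$ of $\A_0k^{1/p}$ and $\D k^{1/p}$, and let $L^p_-=(L^p_+)^*$. We use the following known facts.
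\begin{itemize}
\item[(a)] We have $k^{it}\A k^{-it}=\A$ for all real $t$. In any $\sigma$-finite von Neumann algebra such modular invariance is equivalent to maximality \cite{JOS,Xu}.
\item[(b)] For each invertible $h\in\M$ there is a unitary $u\in\M$ such that $uh$ and $(uh)^{-1}$ lie in $\A$. (The factorization in \cite{JS} uses an isometry, which is unitary here since $\M$ is finite.)
\item[(c)] The space $L^p_+$ is also the closure of $k^{1/p}\A_0$. For $1<p<\infty$ we have a topological direct sum $L^p=L^p_+\oplus L^p_0\oplus L^p_-$, which is orthogonal if $p=2$ \cite{Ji}.
\end{itemize}
Let $P^{(p)}_\epsilon$, for $\epsilon\in\{+,0,-\}$, be the three projections in (c). They are completely bounded, that is, their ampliations to $L^p(M_n\otimes\M)$ are uniformly bounded. Indeed (c) holds in every $\sigma$-finite von Neumann algebra, and we may apply it to $B(\ell^2)\bar\otimes\A$.

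If $1/r=1/p+1/q\leq1$, then (c) shows that $L^p_+L^q_+$, $L^p_0L^q_+$ and $L^p_+L^q_0$ lie in $L^r_+$. Also $L^p_0L^q_0\subset L^r_0$ and $\tau(L^1_+)=0$. In particular, for $r>1$,
\begin{equation}\label{compat}
P^{(r)}_\epsilon(xk^{1/q})=P^{(p)}_\epsilon(x)k^{1/q},\qquad x\in L^p.
\end{equation}
We abbreviate $S=P^{(3)}_+-P^{(3)}_-$ and $Q=P^{(3)}_0$. Thus $S(x^*)=-S(x)^*$ and $Q(x^*)=Q(x)^*$. The following is a symmetric form of Cotlar's identity.

\begin{lemma}\label{cotlar}
For $a,b,c\in L^3$ we have
$$\tau(S(a)bS(c))+\tau(S(b)cS(a))+\tau(S(c)aS(b))=\tau(Q(a)bQ(c))-\tau(abc).$$
\end{lemma}

\begin{proof}
We may assume that each of $a,b,c$ lies in one of the three summands, with signs $\epsilon_1,\epsilon_2,\epsilon_3\in\{1,0,-1\}$. The left side is $(\epsilon_1\epsilon_2+\epsilon_2\epsilon_3+\epsilon_3\epsilon_1)\tau(abc)$. If both $1$ and $-1$ occur among the signs, then both sides equal $-\tau(abc)$. If all signs are $0$, both sides vanish. In the remaining cases $abc\in L^1_\pm$, and again both sides vanish.
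\end{proof}

We give the space $B(\M,L^2)$ of bounded linear maps its usual norm, the supremum over the unit ball of $\M$. The unitary group of $\M$ acts isometrically on it by
$$(y\cdot T)(x)=T(xy)y^*.$$
Scalars act trivially, so a projective unitary representation $\pi$ of a group $\Gamma$ in $\M$ gives an action of $\Gamma$. For a finitely supported real measure $\nu$ on the unitary group, put
$$T^\nu=\int y\cdot T\,d\nu(y).$$
Measures on $\Gamma$ will be pushed forward by $\pi$ without comment. For $\beta\in\M$ define
$$S_\beta(x)=S(x\beta)\beta^*,\qquad Q_\beta(x)=Q(x\beta)\beta^*,\qquad \zeta_\nu=\int y\beta\beta^*y^*\,d\nu(y).$$
For $w\in\M$ and unitaries $y,z$ we then have
\begin{equation}\label{gram}
\tau\big(S(wy\beta)\,\beta^*y^*z\beta\,S(\beta^*z^*w^*)\big)=-\langle(y\cdot S_\beta)(w),(z\cdot S_\beta)(w)\rangle .
\end{equation}
The same formula holds for $Q$, without the minus sign.

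\begin{lemma}\label{cubic}
For every finitely supported real measure $\nu$ on the unitary group,
$$\int\Big(3\,\|S_\beta^\nu(\beta^*x^*)\|_2^2+\|Q_\beta^\nu(\beta^*x^*)\|_2^2\Big)\,d\nu(x)=\tau(\zeta_\nu^3).$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{cotlar} to $a=\beta^*x^*y\beta$, $b=\beta^*y^*z\beta$ and $c=\beta^*z^*x\beta$, and integrate $x,y,z$ against $\nu$. The three terms on the left have the same integral, by cyclic symmetry. Now use \eqref{gram} with $w=\beta^*x^*$, and note that $\tau(abc)$ integrates to $\tau(\zeta_\nu^3)$.
\end{proof}

Let $\mathcal I$ be the union of the left ideals $\M\chi_{[1/n,n]}(k)$. It is invariant under right multiplication by real powers of $k$. By a {\em Riesz map} we mean one of the maps
$$T_{\epsilon,v,w}(x)=P^{(2)}_\epsilon(xv)w^*,\qquad v,w\in\mathcal I,\quad\epsilon\in\{+,0,-\}.$$
If $2<p<\infty$ and $\theta=1/2-1/p$, then \eqref{compat} gives
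\begin{equation}\label{change}
T_{\epsilon,v,w}(x)=P^{(p)}_\epsilon(xvk^{-\theta})(wk^\theta)^*,\qquad x\in L^p.
\end{equation}
Hence Riesz maps are completely bounded on $L^p$.

\section{Invariant projections and the nest of a subdiagonal algebra}\label{nests}

By a {\em nest} we mean a totally ordered set $\N$ of projections in $\M$ which contains $0$ and $1$ and is closed under suprema and infima. Its {\em atoms} are the differences of consecutive elements. Let $\Alg\N=\{x\in\M:p^\perp xp=0\text{ for }p\in\N\}$, and let $J(\N)$ be the weak* closed span of the corners $p\M p^\perp$, $p\in\N$. This is an ideal in $\Alg\N$.

Let $E_\N$ be the $\tau$-preserving conditional expectation onto $\N'\cap\M$. For $x\in\M$, the block diagonal parts of $x$ with respect to finite subnests converge weak* to $E_\N(x)$. It follows that $\Alg\N+(\Alg\N)^*$ is weak* dense in $\M$, and that
\begin{equation}\label{split}
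x-E_\N(x)\in J(\N),\qquad x\in\Alg\N.
\end{equation}
Since $E_\N$ vanishes on $J(\N)$, it is multiplicative on $\Alg\N$.

Write $\Lat\A$ for the set of projections $p\in\M$ with $p^\perp\A p=0$. Bhat and Kumar \cite{BK} proved that the invariant projections of a logmodular subalgebra of a factor form a nest. This applies to $\A$ by (b).

\begin{lemma}\label{decomp}
The nest $\N=\Lat\A$ commutes with $\D$ and with $k$. We have $\A=(\A\cap\N')+J(\N)$, and $\A\cap\N'$ is a subdiagonal algebra of $\N'\cap\M$.
\end{lemma}

\begin{proof}
Let $p\in\N$. It commutes with $\D$ since $\D$ is selfadjoint. By (a) the projection $k^{it}pk^{-it}$ is in $\N$. It has the same trace as $p$, and so equals $p$. Therefore $\varphi(dx)=0$ for $d\in\D$ and $x\in p\M p^\perp$, which means that $\Phi(p\M p^\perp)=0$. Now $\A+p\M p^\perp$ is an algebra having $p\M p^\perp$ as an ideal, so $\Phi$ is multiplicative on it. By maximality $p\M p^\perp\subset\A$. Thus $J(\N)\subset\A$, and \eqref{split} gives the decomposition, with $\A\cap\N'=E_\N(\A)$. The last assertion follows since $\D\subset\N'$ and $E_\N(\A+\A^*)$ is weak* dense in $\N'\cap\M$.
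\end{proof}

The next lemma is our source of invariant projections.

\begin{lemma}\label{super}
Let $q\in\M_+$ satisfy $bqb^*\leq\|b\|^2q$ for all $b\in\A$. Then $r_t=\chi_{(t,\infty)}(q)$ belongs to $\Lat\A$ for every real $t$.
\end{lemma}

\begin{proof}
Replacing $q$ by $q+1$, we may assume that $q$ is invertible. Suppose that $r=r_t$ is not $0$ or $1$. Let $0<\delta<1$ and $h=r+\delta r^\perp$. By (b) there is a unitary $u$ such that $a=uh$ is invertible in $\A$. We claim that $u$ commutes with $q$.

Since $\|a\|=1$ we have $u(qr)u^*\leq aqa^*\leq q$. Put $r'=uru^*$. Compressing by $r'$ and taking traces gives $\tau(qr)\leq\tau(qr')$. As $\tau(r)=\tau(r')$,
$$0\geq\tau((q-t)(r-r'))=\tau((q-t)_+(1-r'))+\tau((q-t)_-r').$$
Hence $r\leq r'$, so $r=r'$. Thus $u(qr)u^*\leq qr$, and equality holds since the traces agree. Next apply the hypothesis to the contraction $\delta a^{-1}=u^*(\delta r+r^\perp)$. We obtain $u^*(qr^\perp)u\leq qr^\perp$, and again equality holds. This proves the claim.

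Let $f$ be a strictly positive step function on the spectrum of $q$, whose steps are open on the left and closed on the right. Then $f(q)$ is a product of a positive scalar, operators $h$ as above, and their inverses. So there is a unitary $u_f$ commuting with $q$ such that $u_ff(q)$ is invertible in $\A$. If $b\in\A$ and $b'=f(q)bf(q)^{-1}$, then $u_fb'u_f^*\in\A$, and therefore
$$b'qb'^*\leq\|b'\|^2q.$$
By uniform approximation this inequality also holds for $b_n=q^{-n/2}bq^{n/2}$ in place of $b'$. It then says that $\|b_{n+1}\|\leq\|b_n\|$. Consequently, for $0<t<t'$,
$$\|r_t^\perp br_{t'}\|=\|r_t^\perp q^{n/2}b_nq^{-n/2}r_{t'}\|\leq(t/t')^{n/2}\|b\|.$$
Let $n\to\infty$, and then let $t'$ decrease to $t$.
\end{proof}

\section{Averaging over higher rank lattices}\label{lattices}

In this section we fix $12<p<\infty$. For a continuous function $\psi$ on a Lie group, let $\|\psi\|_{(p)}$ be the supremum of the norms of the Schur multipliers $[\psi(s_i^{-1}t_j)]_{i,j\leq n}$ on the Schatten class $S_p^n$, over all $n$ and all group elements $s_i,t_j$. We call $\psi$ a {\em multiplier} if this is finite. The multipliers form an algebra closed under complex conjugation. The norm is invariant under left and right translation, and is not increased by averaging or by pointwise limits. It dominates the multiplier norm used in \cite{LdS,dL}, by \cite[Theorem 1.19]{LdS}.

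Let $H$ be a connected Lie group with finite center and Lie algebra $\mathfrak{sl}_3(\Rdb)$ or $\mathfrak{sp}_4(\Rdb)$, and let $K$ be a maximal compact subgroup.

\begin{theorem}[Lafforgue and de la Salle; de Laat]\label{rigid}
There is $\varepsilon\in C_0(H)$ such that every $K$-biinvariant multiplier $\psi$ has a limit $\psi_\infty$ at infinity, and
$$|\psi(g)-\psi_\infty|\leq\varepsilon(g)\|\psi\|_{(p)},\qquad g\in H.$$
\end{theorem}

\begin{proof}
Since $K$ contains the center, we may take $H$ to be $\mathrm{Sp}_4(\Rdb)$ or $\mathrm{SL}_3(\Rdb)$. The first case is \cite[Proposition 3.2]{dL}. The second is contained in the argument of \cite[Section 5]{LdS}, which we recall since we need the whole Weyl chamber. The estimate proved there is that if $u\mapsto f(u_{11})$ is a multiplier of norm at most $1$ on $\mathrm{SO}(3)$, then $|f(\delta)-f(0)|\leq C|\delta|^\eta$, where $\eta=1/2-2/p$.

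Assume $\|\psi\|_{(p)}\leq1$, and write $\psi(r,s,t)=\psi(\diag(e^r,e^s,e^t))$ for $r\geq s\geq t$ with sum $0$. Apply the estimate to $u\mapsto\psi(aua)$, where $a=\diag(e^{-t},e^{t/2},e^{t/2})$. If $u$ rotates the first two coordinates and $u_{11}=\delta$, then $aua$ is the direct sum of $e^t$ and a $2\times2$ block with corner entry $\delta e^{-2t}$. The norm of this block moves from $e^{-t/2}$ to $e^{-2t}$ as $\delta$ moves from $0$ to $1$. It equals $e^r$ for some $\delta$, and then $\delta\leq e^{t-s}$. Hence
$$|\psi(r,s,t)-\psi(-t/2,-t/2,t)|\leq Ce^{-\eta(s-t)}.$$
So $|\psi(r,s,t)-\psi(-t,0,t)|\leq C'e^{\eta t}$ if $s\geq-1$. Using the inverse transpose, $|\psi(r,s,t)-\psi(r,0,-r)|\leq C'e^{-\eta r}$ if $s\leq1$. For $0\leq s\leq1$ both estimates apply, and they show that $\psi(r,0,-r)$ converges at a uniform exponential rate. At least one of them applies at every point of the chamber.
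\end{proof}

For $p=\infty$ this limit defines an invariant mean on the multipliers \cite{HKL}. For finite $p$ we will obtain invariance from the following Liouville theorem.

\begin{lemma}\label{liouville}
If $\psi$ is a multiplier on $H$ and $\int_K\psi(gug')\,du=\psi(g)$ for all $g,g'\in H$, then $\psi$ is constant.
\end{lemma}

\begin{proof}
Let $P$ be a minimal parabolic subgroup, and $m$ the $K$-invariant probability measure on $H/P$. Since $\psi$ is bounded, Furstenberg's Poisson formula \cite{Fur} gives $f\in L^\infty(H/P)$ with $\psi(g)=\int f(gb)\,dm(b)$. We also regard $f$ as a function on $H$ and on $K$.

Let $X\neq0$ lie in the closed positive Weyl chamber, and let $P_X\supset P$ be the associated parabolic subgroup. The group $K_X=K\cap P_X$ commutes with $\exp X$ and is transitive on $P_X/P$. The elements $\exp(nX)$ contract the open Bruhat cell of $H/P_X$ to the base point. Hence $\exp(nX)m$ converges weakly to the $K_X$-invariant probability measure on $P_X/P$. It follows that the functions $u\mapsto\psi(u\exp(nX))$ converge in $L^2(K)$ to $E_Xf$, where $E_X$ is the orthogonal projection onto the right $K_X$-invariant functions. (This is clear for continuous $f$. The general case follows since the operators involved are $L^2$ contractions.)

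The function $g\mapsto\int_K|\psi(ug)|^2du$ is a $K$-biinvariant multiplier, so it has a limit at infinity. Therefore $\|E_Xf\|_2$ does not depend on $X$. For regular $X$ we have $E_Xf=f$, so the same holds for $X$ on either wall. Thus $f$ is right invariant under both maximal parabolic subgroups containing $P$. These generate $H$, so $f$ is constant.
\end{proof}

\begin{lemma}\label{schur}
Let $T$ be completely bounded on $L^p$. Let $x_1,\dots,x_n$ be contractions in $\M$, let $y_1,\dots,y_n$ be unitaries, and let $v_1,\dots,v_n$ be in the unit ball of $L^2$. Then the Schur multiplier $[\langle(y_j\cdot T)(x_i),v_i\rangle]$ has norm at most $\|T\|_{cb}$ on $S^n_p$.
\end{lemma}

\begin{proof}
For a scalar matrix $\lambda$, the matrix $Z=[\lambda_{ij}T(x_iy_j)y_j^*]$ has norm at most $\|T\|_{cb}\|\lambda\|_p$ in $L^p(M_n\otimes\M)$. So it suffices to show that $Z\mapsto[\langle Z_{ij},v_i\rangle]$ is a contraction from $L^r(M_n\otimes\M)$ to $S^n_r$ for $r=p$. For $r=2$ this holds entry by entry. For $r=\infty$ it holds because
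$$\sum_{i,j}\bar\eta_i\xi_j\langle Z_{ij},v_i\rangle=\big\langle Z(\xi_j1)_j,(\eta_iv_i)_i\big\rangle,\qquad\xi,\eta\in\Cdb^n,$$
where the last inner product is in $(L^2)^n$. Now interpolate.
\end{proof}

\begin{theorem}\label{aveL}
Let $\pi$ be a projective unitary representation in $\M$ of a group $\Gamma$ of type {\rm(L)}. Let $\mathbf T=(T_1,\dots,T_d)$ be a tuple of completely bounded maps on $L^p$. Then the norm closed convex hull of $\Gamma\cdot\mathbf T$ in $B(\M,L^2)^d$ contains a $\Gamma$-fixed point.
\end{theorem}

\begin{proof}
Give $B(\M,L^2)^d$ the sum norm. Let $E$ be the closed span of the orbit, a separable space, and let $\mathcal K$ be its closed convex hull. Let $\mathcal F$ be the set of functionals
$$(F_1,\dots,F_d)\mapsto\sum_l\langle F_l(x_l),v_l\rangle,\qquad\|x_l\|\leq1,\quad\|v_l\|_2\leq1.$$
This set is $\Gamma$-invariant, and a countable subset of it norms $E$. By Lemma \ref{schur}, every matrix $[\ell_i(\gamma_j\cdot\mathbf T)]$ with $\ell_i\in\mathcal F$ and $\gamma_j\in\Gamma$ is a Schur multiplier of norm at most $C=\sum_l\|T_l\|_{cb}$.

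Let $G$ be the ambient Lie group. Let $\tilde E$ be the Banach space of measurable functions $\xi:G\to E$ with $\xi(h\gamma)=\gamma^{-1}\cdot\xi(h)$ and finite norm $\int_{G/\Gamma}\|\xi(h)\|\,dh$, where $G/\Gamma$ has measure $1$. Left translation is a strongly continuous isometric representation of $G$ on $\tilde E$. Choose a Borel fundamental domain $\Omega$, and put $\xi_0(\omega\gamma)=\gamma^{-1}\cdot\mathbf T$ for $\omega\in\Omega$ and $\gamma\in\Gamma$.

Given a countably valued measurable map $\omega\mapsto\ell_\omega$ from $\Omega$ to $\mathcal F$, set $\ell_{\omega\gamma}=\ell_\omega\circ\gamma$ and
$$L(\xi)=\int_{G/\Gamma}\ell_h(\xi(h))\,dh.$$
These functionals $L$ norm $\tilde E$. By invariance of the measure,
$$L(s^{-1}t\xi_0)=\int_{G/\Gamma}\ell_{s^{-1}h}\big(\xi_0(t^{-1}h)\big)\,dh,\qquad s,t\in G.$$
So $g\mapsto L(g\xi_0)$ is a multiplier of norm at most $C$. The same is then true of $g\mapsto L(g\xi)$ for every $\xi$ in the closed convex hull $\mathcal C$ of $G\xi_0$. Note that the elements of $\mathcal C$ take values in $\mathcal K$ almost everywhere.

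Let $G_1$ be a simple factor of $G$. It contains a Lie subgroup $H$ of the kind considered above \cite[Proposition I.1.6.2]{Mar}. For $\xi\in\mathcal C$ and $g\in H$, put $\xi_g=\int_K\int_Kugu'\xi\,du\,du'$. Applying Theorem \ref{rigid} to each function $g\mapsto L(\xi_g)$ gives
$$\|\xi_g-\xi_{g'}\|\leq C(\varepsilon(g)+\varepsilon(g')).$$
Hence $\xi_g$ converges in norm to some $\xi'\in\mathcal C$ as $g\to\infty$. For fixed $g'\in H$,
$$\int_Kug'\xi'\,du=\lim_{g\to\infty}\int_K\xi_{g'ug}\,du=\xi'.$$
So Lemma \ref{liouville} applies to each function $g\mapsto L(g\xi')$ on $H$, and $\xi'$ is fixed by $H$.

We now use Mautner's argument. Let $X\neq0$ lie in a split Cartan subalgebra of the Lie algebra of $H$. Then $\mathrm{ad}\,X$ is diagonalizable over $\Rdb$ on the Lie algebra of $G_1$. If $Y$ is an eigenvector with eigenvalue $\lambda\neq0$, then $\|\exp(Y)\xi'-\xi'\|=\|\exp(e^{t\lambda}Y)\xi'-\xi'\|$ for all real $t$, so this number is $0$. These eigenvectors generate a Lie subalgebra which is a nonzero ideal. Thus $\xi'$ is fixed by $G_1$.

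If $\xi$ is fixed by another simple factor, then so is $\xi'$. Treating the factors in turn, we obtain a $G$-fixed element of $\mathcal C$. It is constant almost everywhere, and its value is a $\Gamma$-fixed point of $\mathcal K$.
\end{proof}

\section{Averaging over groups with expanding links}\label{links}

By a {\em link} for a group $\Gamma$ we mean a finitely supported probability measure $m$ on $\Gamma\times\Gamma$ which is invariant under
$$(s,t)\mapsto(t,s)\qquad\text{and}\qquad(s,t)\mapsto(s^{-1},s^{-1}t),$$
and whose marginal $\mu$ has support generating $\Gamma$. One should think of a random triangle $(1,s,t)$. The measure $\mu$ is symmetric. The kernel $m(s,t)/\mu(s)$ defines a selfadjoint Markov operator on $L^2(\mu)$. The {\em spectral norm} $\lambda$ of the link is the norm of this operator on the functions of mean zero. A group is of type (S) if it has a link with $\lambda<1/16$.

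\begin{example}\label{random}
Suppose that $\Gamma$ has a finite presentation whose relators have length three and involve every generator. Each relator $rst$ gives the pairs $(r,t^{-1})$, $(s,r^{-1})$, $(t,s^{-1})$ and their transposes. The normalized sum of the point masses at these pairs is a link. Its spectral norm is at most that of the random walk on the usual link graph of the presentation.

Now fix $1/3<d<1/2$. Take $n$ generators, and let each cyclically reduced word of length three be a relator independently with probability $n^{3d-3}$. With probability tending to $1$ as $n\to\infty$, the group is nonelementary hyperbolic (see \cite{Zuk}). The spectral norm of its link tends to $0$ in probability \cite{dLdS}. So there are many nonelementary hyperbolic groups of type (S).
\end{example}

Garland's method compares energies computed in one Hilbert space. In our setting the Hilbert norm varies from point to point, and condition (iii) below controls the variation.

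\begin{lemma}\label{garland}
Let $B(\alpha;\rho,\nu)$ be a real trilinear form on the finitely supported real measures on $\Gamma$, symmetric in $\rho$ and $\nu$. Suppose that
\begin{itemize}
\item[(i)] $B$ is invariant under simultaneous left translation;
\item[(ii)] $\|\Delta\|_\alpha^2:=B(\alpha;\Delta,\Delta)\geq0$ whenever $\alpha$ is a probability measure;
\item[(iii)] $B(\Delta;\Delta,\Delta)=0$ whenever $\Delta$ has total mass $0$.
\end{itemize}
For probability measures put $D(\rho,\nu)=\|\rho-\nu\|_\rho^2$, which equals $\|\rho-\nu\|_\nu^2$ by {\rm(iii)}. Given a link, put $e(\nu)=\sum_s\mu(s)D(\nu,s\nu)$. Then
$$D(\nu,\mu*\nu)\leq e(\nu)\qquad\text{and}\qquad e(\mu*\nu)\leq256\lambda^2e(\nu).$$
\end{lemma}

\begin{proof}
Let $\alpha_1,\alpha_2,\alpha_3$ be probability measures. Put $D_{ij}=D(\alpha_i,\alpha_j)$, $\Delta_1=\alpha_1-\alpha_2$ and $\Delta_2=\alpha_2-\alpha_3$. Then
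\begin{align*}
\|\Delta_2\|_{\alpha_1}^2&=D_{23}+B(\Delta_1;\Delta_2,\Delta_2),\\
\|\Delta_1\|_{\alpha_3}^2&=D_{12}-B(\Delta_2;\Delta_1,\Delta_1),\\
\|\Delta_1+\Delta_2\|_{\alpha_2}^2&=D_{13}-2B(\Delta_1;\Delta_1,\Delta_2)-B(\Delta_1;\Delta_2,\Delta_2).
\end{align*}
Polarizing (iii) gives $B(\Delta_2;\Delta_1,\Delta_1)+2B(\Delta_1;\Delta_1,\Delta_2)=0$. So the three left sides add up to $D_{12}+D_{23}+D_{13}$. Write $a^2,b^2,c^2$ for $D_{12},D_{23},D_{13}$, with $a,b,c\geq0$. The triangle inequalities for the Hilbert seminorms $\|\cdot\|_{\alpha_1}$ and $\|\cdot\|_{\alpha_3}$ give
$$(c-a)^2+(c-b)^2\leq\|\Delta_2\|_{\alpha_1}^2+\|\Delta_1\|_{\alpha_3}^2\leq a^2+b^2+c^2.$$
Thus $c\leq2(a+b)$, and
\begin{equation}\label{quasi}
D_{13}\leq8(D_{12}+D_{23}).
\end{equation}

Put $\bar\nu=\mu*\nu$. Convexity of $\|\cdot\|_\nu^2$ gives $D(\nu,\bar\nu)\leq e(\nu)$. For $s$ in the support of $\mu$, let $\kappa_s=\mu(s)^{-1}\sum_tm(s,t)\,t\nu$. The second symmetry of $m$ says that $\kappa_s=s\kappa_{s^{-1}}$. By \eqref{quasi} and (i),
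$$D(\bar\nu,s\bar\nu)\leq8\big(D(\bar\nu,\kappa_s)+D(\bar\nu,\kappa_{s^{-1}})\big).$$
The function $t\mapsto t\nu-\bar\nu$ has mean zero, and the Markov operator sends it to $s\mapsto\kappa_s-\bar\nu$. We apply the spectral bound in the single Hilbert seminorm $\|\cdot\|_{\bar\nu}$, and then \eqref{quasi} again:
\begin{align*}
e(\bar\nu)&\leq16\sum_s\mu(s)\|\kappa_s-\bar\nu\|_{\bar\nu}^2\leq16\lambda^2\sum_t\mu(t)D(t\nu,\bar\nu)\\
&\leq128\lambda^2\big(e(\nu)+D(\nu,\bar\nu)\big)\leq256\lambda^2e(\nu).\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{aveS}
Let $\Gamma$ have a link with marginal $\mu$ and $\lambda<1/16$, and let $\pi$ be a projective unitary representation of $\Gamma$ in $\M$. For every Riesz map $T$, the averages $T^{\mu^{*n}}$ converge in the norm of $B(\M,L^2)$ to a $\Gamma$-fixed map.
\end{theorem}

\begin{proof}
Fix a contraction $\beta\in\M$. With the notation of Section \ref{prelim}, define
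\begin{align*}
B(\alpha;\rho,\nu)={}&3\,\mathrm{Re}\int\langle S_\beta^\rho(\beta^*x^*),S_\beta^\nu(\beta^*x^*)\rangle\,d\alpha(x)\\
&+\mathrm{Re}\int\langle Q_\beta^\rho(\beta^*x^*),Q_\beta^\nu(\beta^*x^*)\rangle\,d\alpha(x)
+\mathrm{Re}\,\tau\big((2\alpha(\Gamma)-\zeta_\alpha)\zeta_\rho\zeta_\nu\big).
\end{align*}
Condition (i) holds since $T^{\gamma\nu}(x)=T^\nu(x\pi(\gamma))\pi(\gamma)^*$ for every $T$, and $\zeta_{\gamma\nu}=\pi(\gamma)\zeta_\nu\pi(\gamma)^*$. Condition (ii) holds since $2-\zeta_\alpha\geq1$ for a probability measure $\alpha$. Condition (iii) is Lemma \ref{cubic}.

We claim that $D$ controls the norm of $B(\M,L^2)$. Let $\rho,\nu$ be probability measures, and write $\Delta=\rho-\nu$ and $D=D(\rho,\nu)$. The two expressions for $D$ give
\begin{equation}\label{small}
\|\zeta_\Delta\|_2^2\leq D,\qquad\int\|S_\beta^\Delta(\beta^*y^*)\|_2\,d(\rho+\nu)(y)\leq2D^{1/2}.
\end{equation}
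Let $w\in\M$ be a contraction. Apply Lemma \ref{cotlar} to $a=wy\beta$, $b=\beta^*y^*z\beta$ and $c=\beta^*z^*w^*$, and integrate $y$ and $z$ against $\Delta$. The term $\tau(S(b)cS(a))$ integrates to
$$I=\int\tau\big(S_\beta^\Delta(\beta^*y^*)\,w^*S(wy\beta)\big)\,d\Delta(y).$$
Taking adjoints and interchanging $y$ and $z$, we see that $\tau(S(c)aS(b))$ integrates to $\bar I$. Using \eqref{gram} we obtain
$$\|S_\beta^\Delta(w)\|_2^2+\|Q_\beta^\Delta(w)\|_2^2=\|w\zeta_\Delta\|_2^2+2\,\mathrm{Re}\,I\leq D+4\|S\|D^{1/2}.$$
Here we used \eqref{small}, and $\|S(wy\beta)\|_2\leq\|S\|$, the norm of $S$ on $L^3$.

Put $R_\epsilon(x)=P_\epsilon^{(3)}(x\beta)\beta^*$. Each $R_\epsilon$ is a linear combination of $S_\beta$, $Q_\beta$ and $x\mapsto x\beta\beta^*$, and the last of these averages to $x\mapsto x\zeta_\Delta$. Hence
$$\|R_\epsilon^\rho-R_\epsilon^\nu\|\leq C\big(D(\rho,\nu)^{1/2}+D(\rho,\nu)^{1/4}\big),$$
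with $C$ independent of $\rho$ and $\nu$. This is the claim.

Let $\nu_n=\mu^{*n}$. By Lemma \ref{garland}, $D(\nu_n,\nu_{n+1})$ decays exponentially, as does $D(\nu_n,s\nu_n)$ for $s$ in the support of $\mu$. So $R_\epsilon^{\nu_n}$ converges in norm to a map fixed by that support, and hence by $\Gamma$. The sequence $(\nu_n)$ does not depend on $\beta$. By polarization the same holds for all maps $x\mapsto P_\epsilon^{(3)}(x\beta_1)\beta_2^*$, and by \eqref{change} these include the Riesz maps.
\end{proof}

\begin{remark}
For the algebra of a left order, with $\beta=1$, the quantity $D$ is essentially the Cram\'er--von Mises distance between two distribution functions. The claim above is a noncommutative form of the fact that this distance controls the uniform one.
\end{remark}

\section{The triangularization theorem}\label{triang}

Let $\mathfrak R$ denote the class of II$_1$ factors generated by a projective unitary representation of a group of type (L) or (S), together with their amplifications. It contains $L(\Gamma)$ for each such group with infinite conjugacy classes, for example $L(\mathrm{PSL}_n(\Zdb))$ for $n\geq3$.

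\begin{theorem}\label{main}
Let $\A$ be a subdiagonal algebra of a factor $\M\in\mathfrak R$. Then $f\M f\subset\D$ for every atom $f$ of $\Lat\A$. In particular, if $\A\neq\M$ then $\A$ has an invariant projection in $\M$ other than $0$ and $1$.
\end{theorem}

\begin{proof}
The second assertion follows from the first, since $1$ is an atom of the nest $\{0,1\}$.

The first assertion passes from a factor to its corners. Indeed if $\A$ is subdiagonal in $e\M e$, then $\A+e\M e^\perp+e^\perp\M e^\perp$ is subdiagonal in $\M$, with expectation $x\mapsto\Phi(exe)+e^\perp xe^\perp$ and with nest $\Lat\A\cup\{1\}$. Also $M_n$ is generated by the finite group of signed permutation matrices. So we may assume that $\M$ is generated by $\pi(\Gamma)$, with $\Gamma$ of type (L) or (S), and a finite group $W$ of unitaries commuting with $\pi(\Gamma)$.

Let $f$ be an atom. It commutes with $k$ by Lemma \ref{decomp}. Choose $N$ such that the projection $g=f\chi_{[1/N,N]}(k)$ is nonzero. Put
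$$\beta=k^{1/6}g,\qquad V=\mathrm{span}\{g,\beta^2\}\subset f\M f\cap\mathcal I.$$
The maps $T_{\epsilon,v,w}$ with $v,w\in V$ span a finite dimensional space. Apply Theorem \ref{aveL} or Theorem \ref{aveS} to a finite spanning set of them, and then average over $W$. We obtain finitely supported probability measures $\nu_n$ on the unitary group such that each $T_{\epsilon,v,w}^{\nu_n}$ converges in $B(\M,L^2)$ to a map fixed by $\pi(\Gamma)$ and $W$. These averages are uniformly bounded as operators on $L^2$. So each limit is a bounded operator on $L^2$ commuting with right multiplication by $\M$. Thus there are elements $q_\epsilon(v,w)\in\M$, sesquilinear in $v,w\in V$, with
\begin{equation}\label{unif}
\sup_{\|x\|\leq1}\|T_{\epsilon,v,w}^{\nu_n}(x)-q_\epsilon(v,w)x\|_2\to0.
\end{equation}
Summing over $\epsilon$, we see that $x\int yvw^*y^*d\nu_n(y)\to\sum_\epsilon q_\epsilon(v,w)x$ for all $x\in\M$. Comparing with the case $x=1$ shows that this sum is central. Taking traces,
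\begin{equation}\label{sum}
q_+(v,w)+q_0(v,w)+q_-(v,w)=\tau(vw^*)1.
\end{equation}

We first show that these elements are scalar on $f$. Write $P_\epsilon=P^{(2)}_\epsilon$, and let a contraction $b\in\A$ act on $L^2$ by left multiplication. It leaves $L^2_+$ and $L^2_+\oplus L^2_0$ invariant. Hence $bP_+b^*\leq P_+$ and $b(P_++P_0)b^*\leq P_++P_0$. If $b\in\A_0$ then even $b(P_++P_0)b^*\leq P_+$. Now $T^{\nu_n}_{\epsilon,v,v}$ is an average of operators $R^*P_\epsilon R$, where $R$ is right multiplication by $yv$. So the elements $q_\epsilon=q_\epsilon(v,v)$ are positive, both $q_+$ and $q_++q_0$ satisfy the hypothesis of Lemma \ref{super}, and
\begin{equation}\label{strict}
b(q_++q_0)b^*\leq q_+,\qquad b\in\A_0,\quad\|b\|\leq1.
\end{equation}
Every projection in $\Lat\A$ either dominates $f$ or is orthogonal to it. By Lemma \ref{super}, \eqref{sum} and polarization, there are positive sesquilinear forms $t_\epsilon$ on $V$ with
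$$q_\epsilon(v,w)f=fq_\epsilon(v,w)=t_\epsilon(v,w)f.$$

Next we compare $t_+$ with $t_-$. Since $P_+(\xi)^*=P_-(\xi^*)$, for $v,w\in V$ we have
$$\iint\|P_+(w^*x^*yv)\|_2^2\,d\nu_n(y)d\nu_n(x)=\iint\|P_-(v^*y^*xw)\|_2^2\,d\nu_n(x)d\nu_n(y).$$
The left side is $\int\langle T^{\nu_n}_{+,v,v}(w^*x^*),w^*x^*\rangle\,d\nu_n(x)$. Because \eqref{unif} is uniform in $x$, this converges to $t_+(v,v)\|w\|_2^2$. Likewise the right side converges to $t_-(w,w)\|v\|_2^2$. With \eqref{sum}, it follows that there is a constant $t\in[0,1/2]$ such that
$$t_+(v,w)=t_-(v,w)=t\,\tau(vw^*),\qquad t_0(v,w)=(1-2t)\,\tau(vw^*).$$

We now use Cotlar's identity to determine $t$. By \eqref{change},
$$S_\beta=T_{+,\beta^2,g}-T_{-,\beta^2,g},\qquad Q_\beta=T_{0,\beta^2,g}.$$
Since $\beta=f\beta$, \eqref{unif} shows that, uniformly over unitaries $x$,
$$S_\beta^{\nu_n}(\beta x^*)\to0,\qquad Q_\beta^{\nu_n}(\beta x^*)\to(1-2t)\tau(\beta^2)\beta x^*$$
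in $L^2$. Also the bounded sequence $\zeta_{\nu_n}$ converges in $L^2$ to $\tau(\beta^2)1$, by the proof of \eqref{sum}. Passing to the limit in Lemma \ref{cubic} gives
$$(1-2t)^2\tau(\beta^2)^3=\tau(\beta^2)^3.$$
Hence $t=0$.

Take $v=g$ in \eqref{strict}. We have $fq_+f=0$ and $q_++q_0\geq\tau(g)f$. So $fbfb^*f=0$ for $b\in\A_0$, that is, $f\A_0f=0$. Finally let $x\in f\M f$. For $y\in\A_0\cup\A_0^*$ we have
$$\varphi(yx)=\tau(k\,fyf\,x)=0=\varphi(y\Phi(x)).$$
Also $\varphi(yx)=\varphi(y\Phi(x))$ for $y\in\D$. By weak* density this holds for all $y\in\M$. Since $\varphi$ is faithful, $x=\Phi(x)\in\D$.
\end{proof}

\section{Classification and applications}\label{apps}

For a nest $\N$ in $\M$, let $z$ be the complement of the sum of its atoms $f$, and put $\M_c(\N)=z(\N'\cap\M)$. Then
$$\N'\cap\M=\Big(\bigoplus_ff\M f\Big)\oplus\M_c(\N).$$
We call $\M_c(\N)$ the {\em continuous part} of the relative commutant. It is either zero or has diffuse center. Given a subdiagonal algebra $\B$ of $\M_c(\N)$ (the zero algebra if $z=0$), define
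$$\A(\N,\B)=\{x\in\Alg\N:zE_\N(x)\in\B\}.$$

\begin{theorem}\label{class}
In any II$_1$ factor with separable predual, $\A(\N,\B)$ is a subdiagonal algebra whose nest of invariant projections is $\N$. If $\M\in\mathfrak R$, then $(\N,\B)\mapsto\A(\N,\B)$ is a bijection onto the set of all subdiagonal algebras of $\M$.
\end{theorem}

\begin{proof}
The algebra $\tilde\B=(\bigoplus_ff\M f)\oplus\B$ is subdiagonal in $\N'\cap\M$, with expectation $\Psi$ say. We have $\A(\N,\B)=\tilde\B+J(\N)$ by \eqref{split}. The facts at the start of Section \ref{nests} show that this is subdiagonal, with expectation $\Psi\circ E_\N$.

Let $p$ be invariant under $\A(\N,\B)$. For $e\in\N$ we have $p^\perp e\M e^\perp p=0$, so $e\leq p$ or $p\leq e$ since $\M$ is a factor. If $p\notin\N$, then $p$ lies strictly between two consecutive elements of $\N$. This contradicts invariance under $f\M f$ for the corresponding atom $f$. So the algebra determines $\N$, and hence $\B$.

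Finally let $\A$ be subdiagonal in $\M\in\mathfrak R$, and put $\N=\Lat\A$. By Theorem \ref{main}, $\D$ contains $\bigoplus_ff\M f$, and hence $z$. By Lemma \ref{decomp}, $\B=z(\A\cap\N')$ is subdiagonal in $\M_c(\N)$, and $\A=\A(\N,\B)$.
\end{proof}

\begin{corollary}\label{cons}
Let $\M\in\mathfrak R$, and let $\A\neq\M$ be a subdiagonal algebra of $\M$.
\begin{itemize}
\item[(1)] $\A$ is contained in $\{x\in\M:p^\perp xp=0\}$ for some projection $p\neq0,1$. These algebras are exactly the maximal elements, under inclusion, of the set of proper subdiagonal algebras.
\item[(2)] $\D$ is not an irreducible subfactor. If $\D'\cap\M$ is finite dimensional, then $\A=\Alg\N$ for a finite nest $\N$.
\item[(3)] If $\D=\Cdb1$, then $\A$ has an invariant projection of every trace in $[0,1]$.
\item[(4)] Some projection other than $0$ and $1$ commutes with every unitary in $\A$.
\end{itemize}
\end{corollary}

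\begin{proof}
Item (1) follows from Theorem \ref{main}, since the algebra displayed there has nest $\{0,p,1\}$. For (2), note that $\Lat\A\subset\D'\cap\M$, and use Theorem \ref{class}. In (3) the nest has no atoms by Theorem \ref{main}. For (4), let $p\in\Lat\A$ and let $u\in\A$ be unitary. Then $upu^*\leq p$, and equality holds since the traces agree.
\end{proof}

Item (4) says that the inner functions of a proper noncommutative $H^\infty$ algebra never generate such a factor. This has the following consequence.

\begin{corollary}\label{order}
No factor in $\mathfrak R$ is a crossed product, possibly twisted by a cocycle, of a von Neumann algebra by a nontrivial left-orderable group.
\end{corollary}

\begin{proof}
Suppose that $\M=\D\rtimes\Lambda$, with canonical unitaries $u_s$. The weak* closed span of the spaces $\D u_s$, $s\geq1$, is a proper subdiagonal algebra for the canonical expectation onto $\D$. Its unitaries generate $\M$, contrary to Corollary \ref{cons} (4).
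\end{proof}

A left-orderable group of type (L) would be torsion-free, and so would have infinite conjugacy classes. Taking $\M=L(\Gamma)$, we obtain a new proof of the theorem of Deroin and Hurtado \cite{DH} for these lattices.

\begin{corollary}
Every tracial von Neumann algebra with separable predual embeds in a II$_1$ factor all of whose subdiagonal algebras are of the form $\A(\N,\B)$.
\end{corollary}

\begin{proof}
By Example \ref{random} there is a nonelementary hyperbolic group $\Gamma$ of type (S). Chifan, Drimbe and Ioana \cite{CDI} proved that, for any acylindrically hyperbolic group, every tracial von Neumann algebra with separable predual embeds in a II$_1$ factor generated by a unitary representation of that group. For $\Gamma$ this factor is in $\mathfrak R$.
\end{proof}

\begin{remark}
1)\ Suppose that a weak* closed unital subalgebra $\A$ of $\M$ is logmodular, and that the $\tau$-preserving expectation onto $\A\cap\A^*$ is multiplicative on $\A$. Then $\A$ is subdiagonal \cite{BLchar}. So for $\M\in\mathfrak R$ our results describe all such logmodular algebras.

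\smallskip

2)\ The algebra $\B$ in Theorem \ref{class} is arbitrary, so no rigidity of $\M$ can remove it. For example, take a continuous nest generating a maximal abelian subalgebra, and let $\B$ be a copy of the classical $H^\infty$ in that subalgebra. This gives an algebra as in Corollary \ref{cons} (3). If $\M=L(\Gamma)$ with $\Gamma$ hyperbolic, then $\M_c(\N)$ is always amenable, by Ozawa's solidity theorem \cite{Oz}.

\smallskip

3)\ We do not claim that the constant $1/16$ is sharp. Both averaging theorems use more than property (T), and we make no assertion about property (T) factors in general. Nor does our method cover irreducible lattices in products of rank one groups, which are included in \cite{DH}. We do not know whether Theorem \ref{main} holds for their factors.
\end{remark}

\end{document}
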